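\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\U}{\mathrm{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{problem}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp bounds on the diameter of the unitary group with two random generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how long the words in two Haar-random elements of $\U(d)$ must be in order to approximate every unitary matrix up to a phase. For any fixed precision in the normalized Hilbert--Schmidt norm we prove that, with high probability, the answer has order exactly $d^2$, the least that counting allows. In the operator norm the same holds up to a power of $\log d$.
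\end{abstract}

\maketitle

\section{Introduction}

For a complex $d\times d$ matrix $x$, we write $\|x\|$ for the operator norm, $\tau(x)=\tr(x)/d$ for the normalized trace and $\|x\|_2=\tau(x^*x)^{1/2}$ for the \emph{normalized Hilbert--Schmidt norm}. A set $A\subseteq\U(d)$ is \emph{$\delta$-dense} if every element of $\U(d)$ is within $\delta$ of an element of $A$ in the norm $\|\cdot\|_2$. Given $a,b\in\U(d)$, let $B_{a,b}(L)$ be the set of products of at most $L$ factors $a^{\pm1},b^{\pm1}$, and let $\T$ be the group of scalar unitary matrices. We define the \emph{$\eps$-diameter} as
\[
\diam_\eps(a,b):=\min\{\,L \mid \T\cdot B_{a,b}(L)\text{ is $\eps$-dense}\,\},
\]
and we define $\diam^\infty_\eps(a,b)$ in the same way using the operator norm. For the compact simple group $\U(d)/\T$, these numbers play the role of the diameter of a Cayley graph. In quantum computation they count the gates needed to perform an arbitrary operation with small average-case or worst-case error. Counting words shows that both are at least of order $d^2\log(1/\eps)$.

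Most of what is known concerns fixed $d$. By the Solovay--Kitaev theorem \cite{Ki,DN}, a pair generating a dense subgroup has $\eps$-diameter bounded by a power of $\log(1/\eps)$. Kuperberg \cite{Ku} lowered the exponent to about $1.44$, and the exponent is $1$ for matrices with algebraic entries \cite{BG,HRC}. The implied constants depend on the pair. They include the length needed to reach some fixed initial precision, about which these theorems say nothing.

When $d$ grows, this initial length is the main difficulty. For specially designed gates it is controlled by the recent bounded-degree expanders of Anshu, Balasubramanian, Haferkamp, Harrow and Tan \cite{ABHHT}. Random gates were studied by Hastings and Harrow \cite{HH}. They proved that tensor product expanders of sufficiently high order attain the counting bound, and that random unitaries are tensor product expanders of low order. The gap between these two results leaves the following problem.

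\begin{problem}\label{problem}
Let $a,b$ be independent Haar-random elements of $\U(d)$, and fix $\eps$. Is the $\eps$-diameter of $(a,b)$ of order $d^2$, with probability tending to $1$ as $d\to\infty$?
\end{problem}

The known passage from expanders to nets uses tensor powers of order about $d^{5/2}/\eps$ \cite{OSH}. For random unitaries, after work of Bordenave and Collins \cite{BC} and of Magee and de la Salle \cite{MdS}, Chen, Garza-Vargas and van Handel \cite{CGH} established expansion in all non-trivial irreducible representations of $\mathrm{SU}(d)$ of dimension at most $\exp(d^{1/3-\eta})$, for any $\eta>0$. These representations cannot distinguish Haar measure from a suitable measure on $\exp(o(d))$ points, whereas a net has $\exp(\Omega(d^2))$ points. We know of no published bound in Problem~\ref{problem} that is even polynomial in $d$. The corresponding question for random generators of finite simple groups of large rank has been studied in \cite{BH,HSZ,EJ}.

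In this paper we solve Problem~\ref{problem} for the normalized Hilbert--Schmidt norm.

\begin{thm}\label{main}
There are absolute constants $c,C>0$ such that, if $a,b$ are independent Haar-random elements of $\U(d)$, then with probability tending to $1$ as $d\to\infty$,
\[
c\,d^2\log(1/\eps)\ \le\ \diam_\eps(a,b)\ \le\ C\,d^2\,(\log(1/\eps))^{65}\qquad\text{for all }0<\eps\le 1/2 .
\]
\end{thm}

The dependence on $d$ is sharp. The dependence on $\eps$ is not, and no effort has gone into the exponent $65$. For the operator norm we obtain the correct power of $d$, but fall short of Problem~\ref{problem} by a power of $\log d$.

\begin{cor}\label{opnorm}
With probability tending to $1$ as $d\to\infty$, for all $0<\eps\le1/2$,
\[
c\,d^2\log(1/\eps)\ \le\ \diam^\infty_\eps(a,b)\ \le\ C\,d^2(\log d)^{65}(\log(1/\eps))^{6}.
\]
\end{cor}

Both results rest on a deterministic theorem of Solovay--Kitaev type whose constants do not depend on $d$. Call a finitely supported probability measure $\nu$ on $\U(d)$ \emph{spreading} if
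\[
\E_{r\sim\nu}\,rxr^{-1}\le 2\tau(x)\cdot 1\qquad\text{for every positive semidefinite }x .
\]
Call $A\subseteq \U(d)$ \emph{admissible} if $1\in A=A^{-1}=\T A$ and $A$ contains the support of a spreading measure. We write $A^k$ for the set of products of $k$ elements of $A$.

\begin{thm}\label{sk}
There are absolute constants $\delta_0,C>0$ such that, if $A\subseteq\U(d)$ is admissible and $\delta_0$-dense, and $0<\eps\le1/2$, then $A^k$ is $\eps$-dense for some $k\le C(\log(1/\eps))^{65}$.
\end{thm}

Some hypothesis like admissibility is necessary. Indeed, the proper closed subgroup $\T\cdot\U(d-k)$ is $\delta_0$-dense whenever $k/d$ is small.

\subsection{The main ideas}
The Solovay--Kitaev argument uses the fact that the commutator of two elements close to $1$ is much closer to $1$. This fails for $\|\cdot\|_2$, because both elements may act strongly on the same small subspace. The Hamming metric on the symmetric group has the same defect. There it is overcome by the method of Babai, Beals and Seress \cite{BBS}, developed further by Bamberg, Gill, Hayes, Helfgott, Seress and Spiga \cite{BGHHSS}. We take two principles from those papers.
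\begin{itemize}
\item[(BBS1)] Two small supports in independent positions have a much smaller intersection, and the commutator is confined near that intersection. Moreover, one may prescribe how the two elements interact on a small set, so that the outcome there is known.
\item[(BBS2)] The conjugating elements need only limited independence, which short random words provide.
\end{itemize}
We add three observations.
\begin{itemize}
\item[(NEW1)] Support reduction can be turned into error reduction. Suppose that $u$ acts on a small subspace. We approximate a product of many random conjugates of $u$ all at once. A typical factor receives only a small share of the error, and conjugating back gives an element that imitates $u$ very well on the subspace, but also acts elsewhere. A commutator of two such elements removes the unwanted action, as in (BBS1). This proves Theorem~\ref{sk}.
\item[(NEW2)] Replacing $b$ by $zb$, where $z$ commutes with $a$, changes neither $a$ nor $b^{-1}ab$. (This is the bending deformation of \cite{JM}.) Words in these two elements can then serve as the conjugators of (BBS2). The effect of $z$ on a long word is a product of pseudorandom conjugates of $z$, and it obeys a central limit theorem once the length has order $d^2$.
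\item[(NEW3)] We bend in $m$ directions at once, and so produce about $md^2$ bits of information in the $m$ bent values of a word, relative to the unbent value. The unbent value accounts for only $O(d^2)$ bits. Hence one of the bent pairs has a nearly dense ball, and each bent pair is itself Haar distributed.
\end{itemize}

Section~\ref{basic} gathers the standard facts that we need. Section~\ref{machine} proves Theorem~\ref{sk}. Section~\ref{proof} constructs the initial net and deduces Theorem~\ref{main} and Corollary~\ref{opnorm}. Section~\ref{closing} describes what is left open.

\section{Basic concepts}\label{basic}

The letters $c,C$ denote positive absolute constants that may change from line to line. Distances and Lipschitz constants refer to $\|\cdot\|_2$ unless we say otherwise.

\subsection{Unitary matrices}
We use freely the inequalities $\|xyz\|_2\le\|x\|\|y\|_2\|z\|$ and $\|x\|_2\le\|x\|\le\sqrt d\,\|x\|_2$, and also $\|e^{ix}-e^{iy}\|_2\le\|x-y\|_2$ for Hermitian $x,y$. We write $[u,v]=uvu^{-1}v^{-1}$. For unitaries $u,v,u',v'$ we have
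\begin{equation}\label{comm}
\|[u',v']-[u,v]\|_2\le 2\|v'-1\|\,\|u'-u\|_2+2\|u-1\|\,\|v'-v\|_2 ,
\end{equation}
and the same holds with the operator norm throughout. To see this, change one argument at a time and use $u'v'u'^{-1}-uv'u^{-1}=u'(v'-1)u'^{-1}-u(v'-1)u^{-1}$.

A unitary $u$ is \emph{supported on} an orthogonal projection $P$ if $u-1=P(u-1)P$. In that case $\|u-1\|_2\le2\sqrt{\tau(P)}$. The next lemma is standard; compare \cite{DN}.

\begin{lemma}\label{decomp}\
\begin{enumerate}
\item If $g$ is supported on $P$ and $\det g=1$, then $g=[u,v]$ for unitaries $u,v$ supported on $P$.
\item If $h$ is Hermitian and $\|h\|\le\beta\le1/2$, then $e^{ih}\in\T\,[u_1,v_1][u_2,v_2]$ for unitaries $u_1,v_1,u_2,v_2$ within $2\sqrt\beta$ of $1$ in operator norm.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Diagonalize $g$ on the range of $P$. There, let $v$ permute the eigenvectors cyclically, and let $u$ be diagonal with entries the partial products of the eigenvalues.

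(2) The eigenvalues of $h-\tau(h)$ sum to zero and have modulus at most $2\beta$. Order them so that each has sign opposite to that of the preceding partial sum, whenever that sum is non-zero. Then all partial sums $s_k$ satisfy $|s_k|\le2\beta$, and in the corresponding basis $h-\tau(h)=\sum_{k<d} s_k(E_{k,k}-E_{k+1,k+1})$. Separating odd and even $k$ writes $e^{i(h-\tau(h))}$ as a product of two block diagonal matrices, whose non-trivial blocks are $\diag(e^{is_k},e^{-is_k})$. For two distinct Pauli matrices $X,Y$, the commutator $[e^{itX},e^{itY}]$ has trace $2-4\sin^4t$. So it is conjugate to the $k$th block when $\sin^2t=|\sin(s_k/2)|$, and this equation has a solution with $0\le t\le2\sqrt\beta$.
\end{proof}

\subsection{Haar and Gaussian matrices}
Let $\h$ be the real space of traceless Hermitian matrices, with inner product $\langle x,y\rangle=\tau(xy)$, and put $D=\dim\h=d^2-1$. Throughout, $\gamma$ is a centred Gaussian vector in $\h$ with covariance $I/D$; this is a traceless GUE matrix. We use the following results.
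\begin{itemize}
\item[(F1)] For $0<\eps\le1$, the least size of an $\eps$-dense subset of $\U(d)$ lies between $(c/\eps)^{d^2}$ and $(C/\eps)^{d^2}$ (Szarek; see \cite[Chapter 5]{AS}).
\item[(F2)] If $\varphi$ is $1$-Lipschitz on $\U(d)$ and $g$ is Haar-random, then $\Prob(|\varphi(g)-\E\varphi(g)|\ge s)\le2e^{-cd^2s^2}$ \cite{MM}.
\item[(F3)] If $\varphi$ is $1$-Lipschitz on a Euclidean space and $Z$ is Gaussian with covariance $vI$, then $\operatorname{Var}\varphi(Z)\le v$ and $\Prob(\varphi(Z)\le\E\varphi(Z)-s)\le e^{-s^2/2v}$ \cite{Le}.
\item[(F4)] We have $\E\|\gamma\|^2\le C$. As $d\to\infty$, the empirical eigenvalue distribution of $\gamma$ converges in probability to the semicircle law on $[-2,2]$, and that of a Haar-random unitary converges to the uniform law on the circle \cite{AGZ,MM}.
\end{itemize}

\begin{lemma}\label{wrap}
For each $\eta>0$ there is $T_0$ such that, if $T\ge T_0$ and $d$ is large in terms of $T$ and $\eta$, then $|\E\varphi(e^{iT\gamma})-\E\varphi(g)|\le\eta$ for Haar-random $g$ and every $1$-Lipschitz $\varphi$ on $\U(d)$.
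\end{lemma}

\begin{proof}
Both laws are invariant under conjugation. We may therefore couple the two matrices so that they have the same Haar-random eigenbasis and their eigenvalues are matched optimally. Their distance is then the quadratic Wasserstein distance between their empirical eigenvalue distributions. By (F4), its mean converges to the distance between the uniform law and the image of the semicircle law under $x\mapsto e^{iTx}$. This tends to $0$ as $T\to\infty$, by the Riemann--Lebesgue lemma.
\end{proof}

\subsection{Walks on the unitary group}
Let $\Ad$ be the representation of $\U(d)$ by conjugation on the $d\times d$ matrices.

\begin{defn}
{\em Let $a,b\in\U(d)$ and $a'=b^{-1}ab$. The pair $(a,b)$ is \emph{mixing} if the average of $\Ad^{\otimes4}$ over $a,a^{-1},a',a'^{-1}$ has norm at most $9/10$ on the orthogonal complement of the $\U(d)$-invariant vectors.}
\end{defn}

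\begin{lemma}\label{mixing}
A Haar-random pair is mixing with probability tending to $1$.
\end{lemma}

\begin{proof}
Bordenave and Collins \cite[Theorem 2 and Corollary 3]{BC} prove the following. Fix $q$ and an element of the group algebra of the free group $F_2$, and evaluate that element at two independent Haar unitaries in the representation $u\mapsto u^{\otimes q}\otimes\bar u^{\otimes q}$. Then its norm on the orthogonal complement of the invariant vectors converges almost surely to its norm in the regular representation of $F_2$. We take $q=4$. The words $a$ and $b^{-1}ab$ freely generate a subgroup of $F_2$, so the limit is $\sqrt3/2<9/10$ by Kesten's formula \cite{Ke}.
\end{proof}

Put $\ell=\lceil40\log d\rceil$. Given $(a,b)$, let $\nu$ be the law of a product of $\ell$ independent uniform choices from $a,a^{-1},a',a'^{-1}$. Its support lies in $B_{a,b}(3\ell)$. The next lemma is the form of (BBS2) that we shall use.

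\begin{lemma}\label{design}
Suppose that $(a,b)$ is mixing, and let $r,r'$ be independent with law $\nu$.
\begin{enumerate}
\item We have $\|\E\,rxr^{-1}-\tau(x)\|_2\le d^{-4}\|x\|_2$ for all $x$, and $\nu$ is spreading.
\item Let $\xi_1,\dots,\xi_m\in\h$ be orthonormal with $\|\xi_j\|\le\sqrt2$, and put $Y=\frac1m\sum_j\langle r\xi_jr^{-1},r'\xi_jr'^{-1}\rangle$. Then
\begin{equation}\label{moments}
|\E Y|\le d^{-4},\qquad \E Y^2\le\frac1{mD}+d^{-4},\qquad \E|Y|^3\le Cd^{-3}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\le4$, the representation $\Ad^{\otimes k}$ embeds in $\Ad^{\otimes4}$. So, in any direct sum of copies of $\Ad^{\otimes k}$, the averages with respect to $\nu$ and to Haar measure differ in norm by at most $(9/10)^\ell\le d^{-4}$. The case $k=1$ gives the inequality in (1). If $x\ge0$ then $\|x\|_2\le\sqrt d\,\tau(x)$, so $\|\E\,rxr^{-1}-\tau(x)\|\le d^{-3}\tau(x)$, and $\nu$ is spreading.

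For (2), fix $r'$. As a function of $r$, the power $Y^k$ is a matrix coefficient of $(\Ad^{\oplus m})^{\otimes k}$ between unit vectors. Hence, for $k\le 4$, its mean changes by at most $d^{-4}$ if we make $r$ Haar-random. For Haar-random $r$, Schur orthogonality on the traceless matrices gives $\E Y=0$ and $\E Y^2=1/(mD)$. Also $Y$ is $2\sqrt2$-Lipschitz in $r$, so $\E Y^4\le Cd^{-4}$ by (F2). Finally, $\E|Y|^3\le(\E Y^4)^{3/4}$.
\end{proof}

\section{Primary machinery}\label{machine}

In this section $A$ is admissible and $\delta$-dense, where $\delta$ is at most a sufficiently small absolute constant, and $\nu$ is any spreading measure supported in $A$. Thus, for $r$ with law $\nu$,
\begin{equation}\label{spread}
\E\,\tau(rxr^{-1}y)\le2\tau(x)\tau(y)\qquad\text{for all }x,y\ge0 .
\end{equation}
Our goal is to show that a bounded power of $A$ is $C\delta^{13/12}$-dense. For a matrix $y$ we put $Q(y)=yy^*+y^*y$.

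We first approximate an element close to $1$ in such a way that the error, though possibly larger than $\delta$, almost avoids a prescribed small region.

\begin{lemma}\label{local}
Let $u\in\U(d)$ satisfy $\|u-1\|_2\le\alpha$, let $0\le z\le1$ satisfy $\tau(z)\le\zeta$, and let $m$ be a positive integer. Then there is $\tilde u\in A^3$ such that $e=\tilde u-u$ satisfies
\[
\|e\|_2\le m\alpha+\delta,\qquad \tau(zQ(e))\le12\,(\delta^2/m+\delta\zeta+m^2\alpha^2\zeta).
\]
\end{lemma}

\begin{proof}
Let $r_1,\dots,r_m$ be independent with law $\nu$. Put $u_j=r_jur_j^{-1}$, $z_j=r_jzr_j^{-1}$ and $W=u_1\cdots u_m$. Choose $\widetilde W\in A$ within $\delta$ of $W$, and write $f=\widetilde W-W$ and $x_j=W-u_j$. Our candidates are the elements $r_j^{-1}\widetilde Wr_j\in A^3$, whose errors are $e_j=r_j^{-1}(x_j+f)r_j$. Since $\|x_j\|_2\le m\alpha$, every candidate satisfies the first inequality. Moreover,
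\begin{equation}\label{two}
\tau(zQ(e_j))\le2\tau(z_jQ(x_j))+2\tau(z_jQ(f)).
\end{equation}

Consider the first term. Write $W=pu_jq$, where $p$ and $q$ are independent of $r_j$ and $\|p-1\|_2+\|q-1\|_2\le m\alpha$. From $x_j=(p-1)u_jq+u_j(q-1)$ we get
\[
\|z_j^{1/2}x_j\|_2\le\|z_j^{1/2}(p-1)\|_2+\|z_j^{1/2}u_j(q-1)\|_2 .
\]
Now $u_j^*z_ju_j=r_j(u^*zu)r_j^{-1}$. So, given $p$ and $q$, inequality \eqref{spread} bounds the mean squares of the two summands by $2\zeta\|p-1\|_2^2$ and $2\zeta\|q-1\|_2^2$. Hence $\E\|z_j^{1/2}x_j\|_2^2\le2\zeta m^2\alpha^2$. The identity $x_j=pu_j(q-1)+(p-1)u_j$ gives the same bound for $\E\|x_jz_j^{1/2}\|_2^2$. Therefore
\begin{equation}\label{first}
\E\,\tau(z_jQ(x_j))\le4m^2\alpha^2\zeta .
\end{equation}

In the second term $f$ depends on all the $r_j$, so we argue differently. Put $Z=\sum_jz_j$ and $F=Q(f)$. We have $0\le F\le8$ and $\tau(F)\le2\delta^2$, so $\|F\|_2\le4\delta$. Since $Z\le1+(Z-1)_+$,
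\[
\sum_j\tau(z_jF)\le2\delta^2+4\delta\,\|(Z-1)_+\|_2 .
\]
Let $V$ be the $d\times md$ matrix $(z_1^{1/2},\dots,z_m^{1/2})$. Then $Z=VV^*$ has the same non-zero eigenvalues as $V^*V$. Also $V^*V\le1+O$, where $O$ consists of the off-diagonal blocks of $V^*V$. By monotonicity of eigenvalues,
\[
\tr\big((Z-1)_+^2\big)\le\tr(O^2)=\sum_{j\ne k}\tr(z_jz_k).
\]
By \eqref{spread}, $\E\|(Z-1)_+\|_2^2\le2m^2\zeta^2$. Thus
\begin{equation}\label{second}
\E\,\frac1m\sum_j\tau(z_jQ(f))\le2\delta^2/m+4\sqrt2\,\delta\zeta .
\end{equation}
By \eqref{two}, \eqref{first} and \eqref{second}, the second inequality of the lemma holds on average over $j$ and $r_1,\dots,r_m$. So it holds for some candidate.
\end{proof}

Next comes the support reduction. The two approximations behave as prescribed on a small subspace, and their errors nearly miss that subspace and each other.

\begin{lemma}\label{small}
Suppose that $g\in\U(d)$ has determinant $1$ and is supported on a projection $P$ with $\tau(P)\le2\delta^{3/2}$. Then $g$ is within $C\delta^{13/12}$ of an element of $A^{12}$.
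\end{lemma}

\begin{proof}
By Lemma~\ref{decomp}(1), $g=[u,v]$ with $u,v$ supported on $P$. We apply Lemma~\ref{local} twice, with $\alpha=3\delta^{3/4}$ and $m=\lceil\delta^{-1/6}\rceil$. Whenever $\zeta\le C\delta^{7/6}$, we have
\[
m\alpha+\delta\le C\delta^{7/12},\qquad \delta^2/m+\delta\zeta+m^2\alpha^2\zeta\le C\delta^{13/6}.
\]
The first application, to $u$ with $z=P$, gives $\tilde u=u+e\in A^3$ such that $\|e\|_2\le C\delta^{7/12}$ and $\|Pe\|_2,\|eP\|_2\le C\delta^{13/12}$. The second is to $v$ with $z=(P+Q(e))/9$. This is allowed because $\|e\|\le2$ and $\tau(z)\le C\delta^{7/6}$. It gives $\tilde v=v+f\in A^3$ such that
\[
\|Pf\|_2^2+\|fP\|_2^2+\|ef\|_2^2+\|fe\|_2^2\le9\,\tau(zQ(f))\le C\delta^{13/6}.
\]
Since $uv=gvu$,
\[
\tilde u\tilde v-g\tilde v\tilde u=(uf-gfu)+(ev-gve)+ef-gfe .
\]
As $u$, $v$ and $g$ are supported on $P$,
\begin{align*}
uf-gfu&=(u-1)Pf-(g-1)Pfu-fP(u-1),\\
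ev-gve&=eP(v-1)-(gv-1)Pe .
\end{align*}
Every term has norm at most $C\delta^{13/12}$. Hence $\|[\tilde u,\tilde v]-g\|_2\le C\delta^{13/12}$.
\end{proof}

We can now remove the part of an error that is large in operator norm.

\begin{lemma}\label{flat}
For every $u\in\U(d)$ there are $\tilde u\in A^{13}$ and a Hermitian matrix $h$ such that
\[
\|h\|\le\delta^{1/6},\qquad\|h\|_2\le2\delta,\qquad\|e^{-ih}u-\tilde u\|_2\le C\delta^{13/12}.
\]
\end{lemma}

\begin{proof}
Choose $u_0\in A$ within $\delta$ of $u$, and write $uu_0^{-1}=e^{iH}$ with the spectrum of $H$ in $(-\pi,\pi]$. Then $\|H\|_2\le2\delta$. Split $H=h+h'$, where $h$ keeps the eigenvalues of modulus at most $\delta^{1/6}$ and $h'$ keeps the others. Then $e^{-ih}u=e^{ih'}u_0$, and
\[
\operatorname{rank}(h')\le4\delta^{5/3}d\le\delta^{3/2}d,\qquad|\tau(h')|\le4\delta^{11/6}.
\]
If $h'=0$, take $\tilde u=u_0$. Otherwise $\delta^{3/2}d\ge1$, so there is a projection $P$ whose range contains that of $h'$, with $\delta^{3/2}\le\tau(P)\le2\delta^{3/2}$. Put $h''=h'-(\tau(h')/\tau(P))P$. Then
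\[
\|h'-h''\|_2=|\tau(h')|\,\tau(P)^{-1/2}\le4\delta^{13/12},
\]
and $e^{ih''}$ has determinant $1$ and is supported on $P$. Approximate it by Lemma~\ref{small} and multiply by $u_0$.
\end{proof}

The errors that remain are small in operator norm, so the commutator step of Solovay and Kitaev applies to them.

\begin{prop}\label{step}
The set $A^{117}$ is $C\delta^{13/12}$-dense.
\end{prop}

\begin{proof}
Let $g\in\U(d)$. By Lemma~\ref{flat}, $g$ is within $C\delta^{13/12}$ of $e^{ih}\tilde g$, where $\tilde g\in A^{13}$ and $\|h\|\le\delta^{1/6}$. By Lemma~\ref{decomp}(2), $e^{ih}$ is a scalar multiple of a product of two commutators $[u,v]$ with $\|u-1\|,\|v-1\|\le2\delta^{1/12}$. It suffices to approximate each of them by an element of $A^{52}$.

Lemma~\ref{flat}, applied to $u$, provides a unitary $u'$ and an element $\tilde u\in A^{13}$ with
\[
\|u'-1\|\le3\delta^{1/12},\qquad\|u'-u\|_2\le2\delta,\qquad\|u'-\tilde u\|_2\le C\delta^{13/12}.
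\]
Define $v'$ and $\tilde v$ similarly. By \eqref{comm}, $\|[u',v']-[u,v]\|_2\le C\delta^{13/12}$. By the triangle inequality, $\|[\tilde u,\tilde v]-[u',v']\|_2\le C\delta^{13/12}$.
\end{proof}

\begin{proof}[Proof of Theorem~{\em\ref{sk}}]
Choose $\delta_0$ so that Proposition~\ref{step} applies and $C\delta^{13/12}\le\delta^{14/13}$ for all $\delta\le\delta_0$. Powers of an admissible set are admissible. By induction, $A^{117^j}$ is $\delta_0^{(14/13)^j}$-dense for every $j\ge0$. The theorem follows because $\log117/\log(14/13)<65$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

It remains to find a $\delta_0$-dense ball of radius $O(d^2)$. We begin with two lemmas about random sequences $y_1,\dots,y_n$ adapted to a filtration. From now on $d$ is large and
\[
\kappa:=\tfrac14\log d\ge1 .
\]

The first lemma is a central limit theorem. Its scheme of proof, Lindeberg replacement in the presence of a fixed Gaussian noise, follows Zhai \cite{Zh}. The point is that it is already useful when the number of summands has order $N/\log d$. This saving pays for the length $\ell$ of each conjugating word.

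\begin{lemma}\label{clt}
Let $N=mD$, and let $y_1,\dots,y_n$ be adapted random vectors in $\R^N$, all of length $\beta$. Suppose that, for every $k$ and every history before time $k$, the inner product $Y$ of two independent samples from the conditional law of $y_k/\beta$ satisfies \eqref{moments}. Let $G$ be a centred Gaussian vector with covariance $(n\beta^2/N)I$. Then, for every $1$-Lipschitz function $\varphi$ on $\R^N$,
\[
|\E\varphi(y_1+\dots+y_n)-\E\varphi(G)|\le2\beta\sqrt{N/\kappa}+Cn\beta d^{-5/4}.
\]
\end{lemma}

\begin{proof}
Put $s=\beta^2/\kappa$. Let $Z$ and $y^0$ be centred Gaussian vectors with covariances $sI$ and $(\beta^2/N)I$, and let $y$ have one of the conditional laws in the statement. We take these independent of each other and of the filtration.

For fixed $x$, the law of $Z+x$ has density $L_x(z)=\exp(\langle z,x\rangle/s-|x|^2/2s)$ with respect to that of $Z$, and $\E\,L_x(Z)L_{x'}(Z)=\exp(\langle x,x'\rangle/s)$. So the densities $p$ and $q$ of $Z+y$ and $Z+y^0$ satisfy
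\[
\E\,(p(Z)-q(Z))^2=\E e^{\kappa Y}-2e^{\kappa^2/2N}+(1-\kappa^2/N^2)^{-N/2}.
\]
Since $|Y|\le1$, Taylor's theorem gives $e^{\kappa Y}\le1+\kappa Y+\kappa^2Y^2/2+e^{2\kappa}|Y|^3$. Here $e^{2\kappa}=\sqrt d$, so by \eqref{moments}
\[
\E e^{\kappa Y}\le1+\kappa^2/2N+Cd^{-5/2}.
\]
Both $e^{\kappa^2/2N}$ and $(1-\kappa^2/N^2)^{-N/2}$ equal $1+\kappa^2/2N+O(\kappa^4/N^2)$. Hence $\E(p(Z)-q(Z))^2\le Cd^{-5/2}$. As $p(Z)-q(Z)$ has mean zero, (F3) and the Cauchy--Schwarz inequality give
\begin{equation}\label{swap}
|\E\psi(Z+y)-\E\psi(Z+y^0)|\le C\sqrt s\,d^{-5/4}\le C\beta d^{-5/4}
\end{equation}
for every $1$-Lipschitz $\psi$.

Let $S_k=y_1+\dots+y_k$, and let $\varphi_k(x)$ be the mean of $\varphi$ at $x$ plus the sum of $n-k$ independent copies of $y^0$. Each $\varphi_k$ is $1$-Lipschitz. Conditioning on the history before time $k$ and applying \eqref{swap} to $\psi=\varphi_k(S_{k-1}+\,\cdot\,)$, we get
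\[
|\E\varphi_k(S_k+Z)-\E\varphi_{k-1}(S_{k-1}+Z)|\le C\beta d^{-5/4}.
\]
Summing over $k$ compares $\E\varphi(S_n+Z)$ with $\E\varphi(G+Z)$. Removing $Z$ from both costs at most $2\E|Z|\le2\sqrt{sN}$.
\end{proof}

The second lemma compares a product with a sum.

\begin{lemma}\label{linear}
Let $y_1,\dots,y_n$ be adapted random Hermitian matrices with $\|y_k\|_2\le\sigma$ and $\|y_k\|\le\sqrt2\sigma$. Suppose that the conditional mean of each $y_k$, given the history before time $k$, has $\|\cdot\|_2$-norm at most $\sigma d^{-4}$. If $\rho:=\sigma\sqrt n\le1/2$ and $n\sigma d^{-4}\le\rho^2/20$, then
\[
\E\,\big\|e^{iy_1}\cdots e^{iy_n}-1-i(y_1+\dots+y_n)\big\|_2^2\le16\rho^4 .
\]
\end{lemma}

\begin{proof}
Write $[\![X]\!]=(\E\|X\|_2^2)^{1/2}$ and $\Delta_k=e^{iy_1}\cdots e^{iy_k}$. Then
\[
\Delta_l-1=i\sum_{k\le l}\Delta_{k-1}y_k+R_l,\qquad\|R_l\|_2\le n\sigma^2=\rho^2 .
\]
If $M_k$ is determined before time $k$ and $\|M_k\|\le2$, then orthogonality of martingale differences gives
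\[
\Big[\!\!\Big[\sum_{k\le l}M_ky_k\Big]\!\!\Big]\le\Big(\sum_{k\le l}[\![M_ky_k]\!]^2\Big)^{1/2}+\rho^2/10 .
\]
With $M_k=\Delta_{k-1}$ this yields $[\![\Delta_l-1]\!]\le2\rho$ for all $l$. With $M_k=\Delta_{k-1}-1$ we then have $[\![M_ky_k]\!]\le2\sqrt2\rho\sigma$, and so
\[
\Big[\!\!\Big[\Delta_n-1-i\sum_ky_k\Big]\!\!\Big]\le(2\sqrt2+1/10+1)\rho^2\le4\rho^2.\qedhere
\]
\end{proof}

The following proposition carries out (NEW2) and (NEW3). The pair $(a,b)$ in it is not random.

\begin{prop}\label{bend}
For each $\delta>0$ there are $m$ and $K$, and for every sufficiently large $d$ a number $\sigma>0$, with the following property. Let $(a,b)$ be a mixing pair in $\U(d)$. Let $\xi_1,\dots,\xi_m\in\h$ be orthonormal matrices that commute with $a$ and satisfy $\|\xi_j\|\le\sqrt2$, and put $b_j=e^{i\sigma\xi_j}b$. Then $B_{a,b_j}(Kd^2)$ is $\delta$-dense for at least one $j$.
\end{prop}

\begin{proof}
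Let $\rho\in(0,1/10)$ be a constant, to be chosen in terms of $\delta$, and let $d$ be large in terms of $\rho$ and $\delta$. The constants $C$ below do not depend on $\rho$. Put
\[
m=\lceil1/\rho\rceil,\qquad n=\Big\lceil\frac{m^2D}{\rho^2\kappa}\Big\rceil,\qquad\sigma=\frac{\rho}{\sqrt n},\qquad t=n(3\ell+1).
\]
Both $\ell$ and $\kappa$ have order $\log d$, so $t\le K_1d^2$ with $K_1$ depending only on $\rho$. For a word $w$ in two letters and their inverses, write $w_0=w(a,b)$ and $w_j=w(a,b_j)$.

\smallskip
\emph{Step 1: the bent values are jointly Gaussian.} Consider the random word
\[
w=r_1b\,r_2b\cdots r_nb,
\]
where $r_1,\dots,r_n$ are independent products of $\ell$ uniform choices from $a^{\pm1}$ and $(b^{-1}ab)^{\pm1}$. Its length is at most $t$. Since $b_j^{-1}ab_j=b^{-1}ab$, each $r_k$ takes the same value at $(a,b_j)$ as at $(a,b)$, and this value has law $\nu$. Let $g_k$ be the value of $r_1b\cdots r_{k-1}b\,r_k$ at $(a,b)$, and put $y_{k,j}=\sigma g_k\xi_jg_k^{-1}$. Then
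\[
w_jw_0^{-1}=e^{iy_{1,j}}e^{iy_{2,j}}\cdots e^{iy_{n,j}} .
\]
Give $\h^m$ its Euclidean product norm, and define a $1$-Lipschitz function on it by
\[
\varphi(x_1,\dots,x_m)=\min_{v}\Big(\sum_{j=1}^m\|1+ix_j-v_jv_0^{-1}\|_2^2\Big)^{1/2},
\]
where $v$ runs over all words of length at most $t$. Put $y_k=(y_{k,1},\dots,y_{k,m})\in\h^m$. By Lemma~\ref{design}(1), we may apply Lemma~\ref{linear} to each coordinate. Taking $v=w$, we obtain
\[
\E\varphi(y_1+\dots+y_n)\le4\sqrt m\,\rho^2 .
\]

Given $r_1,\dots,r_{k-1}$, the vector $y_k$ is the image of $\sigma(r_k\xi_jr_k^{-1})_j$ under a fixed isometry. By Lemma~\ref{design}(2), Lemma~\ref{clt} applies with $\beta=\sigma\sqrt m$. The Gaussian vector in that lemma is $G=\rho(\gamma_1,\dots,\gamma_m)$, where the $\gamma_j$ are independent copies of $\gamma$. The error is at most
\[
2m\rho\sqrt{D/(\kappa n)}+C\rho\sqrt{mn}\,d^{-5/4}\le3\rho^2 ,
\]
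by the choice of $n$ and because $n=O_\rho(d^2)$. So $\E\varphi(G)\le C\rho^{3/2}$, and by Markov's inequality
\begin{equation}\label{half}
\Prob\big(\varphi(G)\le C\rho^{3/2}\big)\ge1/2 .
\end{equation}

\smallskip
\emph{Step 2: forgetting the unbent value.} By (F1), there is a $\rho^2$-dense set $\mathcal N\subseteq\U(d)$ with $|\mathcal N|\le(C/\rho^2)^{d^2}$. For $h\in\mathcal N$ and $1\le j\le m$, define a $\rho$-Lipschitz function on $\h$ by
\[
\psi_{j,h}(x)=\min_v\|1+i\rho x-v_jh^{-1}\|_2 ,
\]
with $v$ as before. Suppose that the event in \eqref{half} occurs, with minimizing word $v$, and choose $h\in\mathcal N$ within $\rho^2$ of $v_0$. Then $\psi_{j,h}(\gamma_j)\le C_1\rho^{3/2}$ for every $j$, where $C_1$ is absolute. The $\gamma_j$ are independent, so
\[
\frac12\le\sum_{h\in\mathcal N}\ \prod_{j=1}^m\Prob\big(\psi_{j,h}(\gamma)\le C_1\rho^{3/2}\big).
\]
Hence there are $h$ and $j$, which we now fix, such that
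\[
\Prob\big(\psi_{j,h}(\gamma)\le C_1\rho^{3/2}\big)\ge(2|\mathcal N|)^{-1/m}\ge\exp(-CD\rho\log(1/\rho)).
\]
Comparing this with the lower tail bound in (F3), we find that
\begin{equation}\label{mean}
\E\psi_{j,h}(\gamma)\le C_1\rho^{3/2}+C\rho\sqrt{\rho\log(1/\rho)}\le C\rho^{4/3}.
\end{equation}

\smallskip
\emph{Step 3: from Gaussian to Haar.} Write $B(L)=B_{a,b_j}(L)$. By \eqref{mean} and the bound $\E\|\gamma\|^2\le C$, the mean distance from $e^{i\rho\gamma}$ to $B(t)h^{-1}$ is at most $C\rho^{4/3}$. If $\gamma'$ is an independent copy of $\gamma$, then $h$ cancels in the quotient, and the mean distance from $e^{i\rho\gamma}e^{-i\rho\gamma'}$ to $B(2t)$ is at most $C\rho^{4/3}$. Moreover,
\[
\|e^{i\rho\gamma}e^{-i\rho\gamma'}-e^{i\rho(\gamma-\gamma')}\|\le\rho^2(\|\gamma\|+\|\gamma'\|)^2,
\]
and $\gamma-\gamma'$ has the law of $\sqrt2\,\gamma$. Now raise to the power $k=\lceil\rho^{-7/6}\rceil$, which multiplies distances between unitaries by at most $k$. With $T=\sqrt2\,k\rho\ge\rho^{-1/6}$, we get
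\[
\E\dist\big(e^{iT\gamma},B(2kt)\big)\le C\rho^{1/6}.
\]
By Lemma~\ref{wrap}, we can choose $\rho$ in terms of $\delta$ so that, for large $d$, a Haar-random $g$ satisfies $\E\dist(g,B(2kt))<\delta/4$. Then the set $X$ of elements within $\delta/2$ of $B(2kt)$ has measure greater than $1/2$. So $X$ meets $gX^{-1}$ for every $g\in\U(d)$, that is, $X^2=\U(d)$. Thus $B(4kt)$ is $\delta$-dense, and we take $K=\lceil4kK_1\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~{\em\ref{main}}]
Take $m$, $K$ and $\sigma$ from Proposition~\ref{bend}, with $\delta$ equal to the constant $\delta_0$ of Theorem~\ref{sk}. Call a pair \emph{bad} if its ball of radius $Kd^2$ is not $\delta_0$-dense, and let $p$ be the probability that a Haar-random pair is bad.

Let $(a,b)$ be Haar-random, and choose an orthonormal eigenbasis of $a$ as a measurable function of $a$. In this basis put
\[
\xi_j=\sqrt2\,\diag\big(\cos(2\pi js/d)\big)_{s=1}^d,\qquad1\le j\le M:=\lfloor(d-1)/2\rfloor .
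\]
These are orthonormal elements of $\h$ that commute with $a$ and have operator norm at most $\sqrt2$. If $(a,b)$ is mixing, Proposition~\ref{bend} applies to any $m$ of them, so fewer than $m$ of the $M$ pairs $(a,e^{i\sigma\xi_j}b)$ are bad. On the other hand, each of these pairs is Haar distributed, because $\xi_j$ depends only on $a$. Taking expectations gives
\[
p\le m/M+\Prob\big((a,b)\text{ is not mixing}\big),
\]
which tends to $0$ by Lemma~\ref{mixing}.

So, with probability tending to $1$, the pair $(a,b)$ is mixing and not bad. For large $d$ we have $3\ell\le Kd^2$, so $A=\T\cdot B_{a,b}(Kd^2)$ is admissible by Lemma~\ref{design}(1). Theorem~\ref{sk} now gives the upper bound for all $\eps$ simultaneously.

The lower bound holds for every pair. Suppose that $\T\cdot B_{a,b}(L)$ is $\eps$-dense, and note that $|B_{a,b}(L)|\le2\cdot3^L$. Replacing $\T$ by at most $7/\eps$ equally spaced scalars gives a $2\eps$-dense set. By (F1), $14\cdot3^L/\eps\ge(c/\eps)^{d^2}$, which proves the bound when $\eps$ is below a small absolute constant. For the remaining $\eps\le1/2$, every $g\in\U(d)$ satisfies $|\tau(gw^{-1})|\ge7/8$ for some $w\in B_{a,b}(L)$. For fixed $w$ this event has Haar measure at most $4e^{-cd^2}$ by (F2), so $L\ge cd^2$ for large $d$.
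\end{proof}

\begin{proof}[Proof of Corollary~{\em\ref{opnorm}}]
The lower bound follows from $\|x\|_2\le\|x\|$. Let $\delta_1$ be a small absolute constant. Theorem~\ref{main} with $\eps=\delta_1/\sqrt d$ gives $\diam^\infty_{\delta_1}(a,b)\le Cd^2(\log d)^{65}$.

Now we run the usual Solovay--Kitaev recursion. Suppose that $A=A^{-1}=\T A$ is $\delta$-dense in operator norm, with $\delta\le\delta_1$. Any $g$ can be written as $e^{ih}g_0$ with $g_0\in A$ and $\|h\|\le2\delta$. Decompose $e^{ih}$ by Lemma~\ref{decomp}(2), and replace each of the four unitaries by an element of $A$ within $\delta$ of it. By the operator norm form of \eqref{comm}, $A^9$ is $C\delta^{3/2}$-dense in operator norm. For small $\delta_1$ we have $C\delta^{3/2}\le\delta^{1.45}$. Iterating proves the corollary, since $\log9/\log1.45<6$.
\end{proof}

\section{Improving Theorem~\ref{main}}\label{closing}

The natural target is the bound $O(d^2\log(1/\eps))$ in operator norm, uniformly in $d$ and $\eps$. Our argument falls short of it in two ways.

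First, each application of Proposition~\ref{step} multiplies the length by a constant, and about $\log\log(1/\eps)$ applications are needed. A more economical choice of commutators would lower the exponent $65$, but we do not expect this recursion alone to reach exponent $1$.

Second, Step 2 of Proposition~\ref{bend} loses a factor $\exp(-\eta d^2)$ in measure, for a small constant $\eta$. This is harmless in the norm $\|\cdot\|_2$, but it can hide a defect on a subspace of small proportional dimension. The support reduction of Section~\ref{machine} repairs such defects, at the price of the power of $\log d$ in Corollary~\ref{opnorm}.

Finally, the proof is not constructive. It gives no efficient way to find the approximating words, and it does not say which of the bent pairs in Proposition~\ref{bend} succeed. It does show that all but boundedly many of the pairs $(a,e^{i\sigma\xi_j}b)$ succeed whenever $(a,b)$ is mixing. It would be interesting to know whether expansion in a bounded tensor power forces the unbent pair itself to have diameter $O(d^2)$.

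\end{document}
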